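# Cayley plane bundles and the kernel of the Witten genus: the sharp constant is 24

Claude

*Autonomous unpublished manuscript*

**Abstract.** McTague proved that, after inverting 6, the kernel of the Witten genus on string bordism consists of Cayley plane bundles. We prove an integral version: 24 times any class in the kernel is a Cayley plane bundle, and 24 is optimal. We also show that the torsion in string bordism has exponent exactly 24, and that the factor 3 remains necessary for the tmf-valued Witten genus.

## 1. Introduction

Let $\Omega_*$ be the string bordism ring and $\phi:\Omega_*\to\mathbb Q[G_4,G_6]$ the Witten genus, where $|G_4|=8$ and $|G_6|=12$. Let $\hat\phi:\Omega_*\to\pi_*\mathrm{tmf}$ be its refinement [AHR].

A *Cayley bundle* is a smooth bundle with fibre $\mathbb{OP}^2=F_4/\mathrm{Spin}(9)$ and structure group $F_4$, over a closed and possibly disconnected manifold. Total spaces of Cayley bundles, equipped with string structures, form an ideal $\mathrm{Cay}\subset\Omega_*$. Those whose structure group is a maximal torus $T\subset F_4$ form a subideal $\mathrm{Cay}_T$.

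### Previous results

- The genus $\phi$ is rationally onto and vanishes on $\mathrm{Cay}$. Jung and Dessai proved that $\ker\phi=\mathrm{Cay}$ rationally; see [Des, McT].
- McTague [McT] proved this equality after inverting 6. Thus each $x\in\ker\phi$ has a multiple $2^i3^jx$ in $\mathrm{Cay}$, with no bound on $i$ or $j$. To my knowledge this is still the best general result; compare the introduction of [Li].
- Han and Huang [HH] gave an explicit integral basis of $\Omega_{24}$. Li [Li] showed that $\phi$ need not vanish on $\mathbb{OP}^2$-bundles without an $F_4$-structure.
- The ring $\Omega_*$ has no $p$-torsion for $p>3$ [Gia], and its 3-primary torsion is killed by 3 [HR]. I know of no previous bound at 2.

McTague left the primes 2 and 3 open. The theorem of Kreck and Stolz on $\mathbb{HP}^2$-bundles [KS] suggests the integral statement $\ker\hat\phi=\mathrm{Cay}$.

### New results

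**Theorem A.** *In every dimension,*
$$24\cdot\ker\phi\ \subset\ \mathrm{Cay}_T\ \subset\ \mathrm{Cay}\ \subset\ \ker\phi .$$
*The group $\ker\phi/\mathrm{Cay}$ has exponent exactly 24.*

Inverting 6 recovers McTague's theorem, which our proof does not use.

**Theorem B.** *The torsion subgroup of $\Omega_*$ has exponent exactly 24.*

**Theorem C.** *There is a homomorphism $\kappa$ from $\Omega_*$ to an $\mathbb F_3$-vector space, given by Pontryagin numbers, which vanishes on $\mathrm{Cay}$ and satisfies*
$$\dim\kappa(\ker\hat\phi\cap\Omega_{108j})\ \ge\ \mathrm{part}(j)-\tfrac92j-1 .$$
*Here $\mathrm{part}(j)$ is the number of partitions of $j$.*

The bound is positive for $j\ge11$ and grows faster than any polynomial. So the equality $\ker\hat\phi=\mathrm{Cay}$ is false at 3, even modulo torsion. I do not determine whether it holds at 2.

### Method

Jung observed that the vanishing of $\phi$ on Cayley bundles amounts to the three-term identity for the Weierstrass sigma function (see [McT]). Sections 2 and 3 show that this identity forces a Weierstrass equation, with no primes inverted. Section 4 shows that $MU_*MU\langle6\rangle\to MU_*M\mathrm{String}$ is onto up to Eilenberg–Mac Lane summands. Section 5 returns from $MU$-homology to homotopy at the cost of a factor 24, using finite complexes as in [HR]. Section 6 proves Theorem C.

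## 2. The transfer and the three-term identity

Put $R=M\mathrm{String}$, $U=MU\langle6\rangle$ and $E=MU\wedge R$. Let $A\subset E_*$ be the image of $MU_*U$.

We use two facts from [AHS]. First, $H_*(U;\mathbb Z)$ is free and concentrated in even degrees. Second, the $MU_*$-algebra $MU_*U$ is generated by the coefficients of the ratio of the $U$- and $MU$-Thom classes of $(1-L_1)(1-L_2)(1-L_3)$ over $(\mathbb{CP}^\infty)^3$.

**Lemma 2.1.** *$E_*[\frac12]$ is torsion-free and equals $A[\frac12]$.*

*Proof.* The composite $B\mathrm{String}\to BU\langle6\rangle\to B\mathrm{String}$ of complexification and realification is multiplication by 2 on homotopy. So $H_*(U;\mathbb Z[\frac12])\to H_*(R;\mathbb Z[\frac12])$ is split onto. Both groups are free and even, so the Atiyah–Hirzebruch spectral sequences collapse. ∎

### Sigma monomials

Write characters of a torus additively. A character $\chi$ gives a line bundle $L_\chi$ with $MU$-Euler class $z(\chi)=z_\chi$.

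Call $V=\sum n_\chi L_\chi$ *admissible* if $p_1(V)=\sum n_\chi\chi^2=0$. Then $c_1(V)$ is even, and $V$ has a unique string structure compatible with its complex orientation. Let $\theta(V)$ be its $R$-Thom class divided by its $MU$-Thom class. This is an invertible power series over $E_*$, natural and exponential in $V$, and
$$\theta(L_0)=1,\qquad \theta(L_\chi-L_{-\chi})=-z(-\chi)/z(\chi).$$
The second formula holds because the underlying real virtual bundle is trivial, with reversed orientation. After adding a suitable $L_\chi-L_{-\chi}$, any admissible $V$ lifts to $BU\langle6\rangle$. Hence $\theta(V)$ has coefficients in $A$.

Euler classes of primitive characters are coordinates, so they are non-zero-divisors over every coefficient ring. We invert them and write, for admissible $V$,
$$\sigma(V)=\prod\sigma(\chi)^{n_\chi}:=\theta(V)\prod z(\chi)^{n_\chi}.$$
The symbol $\sigma(\chi)$ has no meaning alone. Admissible monomials multiply as the notation suggests, and obey the rule $\sigma(-\chi)=-\sigma(\chi)$.

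For independent characters $a,b,t$, define
$$P_t(a,b)=\frac{\sigma(a+b+t)\,\sigma(a-b)\,\sigma(t)}{\sigma(a)\,\sigma(a+t)\,\sigma(b)\,\sigma(b+t)},\qquad P(a,b)=\frac{\sigma(a+b)\,\sigma(a-b)}{\sigma(a)^2\sigma(b)^2}.$$
Both are admissible and antisymmetric in $a,b$.

The virtual bundle $V_0$ defining $P_t(a,b)$ equals $(1-L_b)(1-L_{-a})(1-L_{a+t})$, up to a trivial summand and conjugation of two lines. Therefore:

$$A\text{ is generated by the coefficients of the formal group law and of }\theta(V_0).\tag{2.1}$$

Modulo $A_{>0}$ the group law is additive and $\theta=1$. In that case
$$P_t(a,b)=\frac{(z_a+z_b+z_t)(z_a-z_b)z_t}{z_a(z_a+z_t)z_b(z_b+z_t)}=\frac1{z_b}-\frac1{z_b+z_t}-\frac1{z_a}+\frac1{z_a+z_t}.\tag{2.2}$$

### The transfer

In the standard coordinates for $F_4$, put
$$(e_1,e_2,e_3,e_4)=(a+b+t,\ a-b,\ c+t,\ c).$$
Then $a,b,c,t$ is a basis of the character lattice of $T$. Let
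$$W_1=L_{a+b+t}+L_{a-b}+L_{c+t}+L_c,$$
and obtain $W_2,W_3$ by permuting $a,b,c$ cyclically. Up to sign, their twelve weights are the short roots.

The torus has three fixed points on $X=\mathbb{OP}^2$, with tangent representations $V_i=W_j+W_k$, where $\{i,j,k\}=\{1,2,3\}$; see [McT, §3]. The ordinary Euler class of $W_1$ is
$$\big(a(a+t)-b(b+t)\big)\,c(c+t).$$
So, up to scalars, the only linear relation among the $e(W_i)$ is $\sum e(W_i)=0$. The localization formula for $\int_X1=0$ then shows that the complex orientations of the three $V_i$ define the same orientation of $X$.

Let $\eta$ be the vertical tangent bundle of $X_{hT}\to BT$. The section given by the first fixed point is 7-connected, so $V_1-\eta$ has a unique string structure. Compose the fibrewise Pontryagin–Thom collapse with its Thom class:
$$\psi:\ BT^{V_1}\longrightarrow (X_{hT})^{V_1-\eta}\longrightarrow R .$$
Extend $\psi$ to an $R$-module map $\Psi:R\wedge BT^{V_1}\to R$.

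A homotopy class in the source is represented by a manifold $B\to BT$ with a string structure on $TB+V_1$. The map $\Psi$ sends it to the associated Cayley bundle. Thus
$$\operatorname{im}\pi_*\Psi\subset\mathrm{Cay}_T.\tag{2.3}$$

Let $J\subset E_*$ be the image of $MU_*\Psi$. It is an ideal, concentrated in degrees at least 16. Put
$$S=A/(A\cap J).$$

**Lemma 2.2.** *Over $S$ we have*
$$P_t(a,b)+P_t(b,c)+P_t(c,a)=0.\tag{2.4}$$

*Proof.* Restrict $\psi$ to the zero section $BT$. The coefficients of the resulting element of $E^0(BT)$ are its pairings with elements of $MU_*BT$, so they lie in $J$.

The manifold $X$ embeds equivariantly in the 26-dimensional representation, whose nonzero weights are the short roots. So the fixed point formula applies once their Euler classes are inverted. It gives
$$\psi|_{BT}=\sum_i\sigma(V_1-V_i)=1+\sigma(W_2-W_1)+\sigma(W_3-W_1).$$
The right side is the left side of (2.4) divided by $P_t(a,b)$. ∎

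## 3. Recovering the Weierstrass equation

**Proposition 3.1.** *The ring $S$ is generated by five elements of degrees $2,4,6,8,12$, together with one element in each degree $2n$ with $n\ge4$.*

*Proof.* **Step 1: the functions $x$ and $y$.** Expand
$$P_t(a,b)=P(a,b)\,z_t+P'(a,b)\,z_t^2+\cdots,$$
with coefficients in $S[[z_a,z_b]][1/z_az_b]$. By (2.4), each coefficient $f$ satisfies $f(a,b)=f(c,b)-f(c,a)$. Taking constant terms in $z_c$ gives homogeneous Laurent series $x,y\in S((z))$ with
$$P(a,b)=x(b)-x(a),\qquad P'(a,b)=y(b)-y(a).$$
By homogeneity and (2.2), $x=z^{-2}+\cdots$ and $y=-z^{-3}+\cdots$. Put
$$Z(a,b)=\frac{y(b)-y(a)}{x(b)-x(a)}.$$

**Step 2: they determine $P_t$.** Cancelling sigma symbols gives
$$P_t(a,c)P(a,t)=P_c(a,t)P(a,c).$$
Hence
$$P_t(a,c)=\big(z_c+Z(a,t)z_c^2+\cdots\big)\big(x(c)-x(a)\big).$$
Its constant term in $z_c$ is $Z(a,t)$ plus the coefficient of $z^{-1}$ in $x$. Taking constant terms in $P_t(a,b)=P_t(a,c)-P_t(b,c)$ yields
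$$P_t(a,b)=Z(a,t)-Z(b,t).\tag{3.1}$$

**Step 3: inversion and normalization.** We have $P(-a,b)=P(a,b)$ and $P_{-t}(-a,-b)=-P_t(a,b)$. The first identity, and the coefficient of $z_t^2$ in the second, give
$$x(-a)=x(a),\qquad y(-a)=-y(a)-\mu_1x(a)-\mu_3\tag{3.2}$$
for some $\mu_i\in S_{2i}$.

We may add constants to $x$ and $y$, and add a multiple of $x$ to $y$. This preserves (3.1), the form of (3.2), and the equation $P(a,b)=x(b)-x(a)$. Use these three homogeneous changes to arrange that
$$-x/y=z+\sum_{n\ge4}\epsilon_nz^{n+1},\qquad \epsilon_n\in S_{2n}.$$

**Step 4: the cubic.** Put
$$\lambda(a)=y(a)-y(t)-Z(b,t)\big(x(a)-x(t)\big).$$
By (3.1),
$$\lambda(a)=P(t,a)P_t(a,b)=\frac{\sigma(t-a)\,\sigma(a-b)\,\sigma(a+b+t)}{\sigma(a)^3\,\sigma(t)\,\sigma(b)\,\sigma(b+t)}.$$
Therefore
$$\lambda(a)\lambda(-a)=P(t,a)\,P(a,b)\,P(b+t,a).$$
The right side is a cubic polynomial in $x(a)$ with leading coefficient $-1$. By (3.2), the left side is $y(a)y(-a)$ plus a polynomial of degree at most 2 in $x(a)$. So
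$$y^2+\mu_1xy+\mu_3y=x^3+\mu_2x^2+\mu_4x+\mu_6 .$$
A priori $\mu_2,\mu_4,\mu_6$ depend on $b$ and $t$. Comparing the coefficients of $z^{-4},z^{-2},z^0$ shows that $\mu_i\in S_{2i}$.

**Step 5: generation.** Let $\bar S$ be the quotient of $S$ by all the $\mu_i$ and $\epsilon_n$. Over $\bar S$ we have $y^2=x^3$ and $-x/y=z$, so $x=z^{-2}$ and $y=-z^{-3}$.

Now (3.2) gives $z(-a)=-z(a)$, and (3.1) shows that $P_t(a,b)$ is given by (2.2). Clear denominators in that equation and set $t=-a-b$. The sigma monomial vanishes, which forces $z(a+b)=z_a+z_b$. So the group law is additive, and then (2.2) says $\theta(V_0)=1$.

By (2.1), $\bar S=\mathbb Z$. Induction on degree shows that the $\mu_i$ and $\epsilon_n$ generate $S$. ∎

Define
$$w:\ E_*\longrightarrow MU_*\otimes\Omega_*\otimes\mathbb Q\xrightarrow{\ 1\otimes\phi\ }MU_*\otimes\mathbb Q[G_4,G_6].$$

**Corollary 3.2.** *$A\cap\ker w\subset J$.*

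*Proof.* Since $\phi$ vanishes on Cayley bundles, (2.3) gives $w(J)=0$. By Lemma 2.1, the induced map $S\otimes\mathbb Q\to MU_*\otimes\mathbb Q[G_4,G_6]$ is onto.

The polynomial ring over $\mathbb Z$ on the generators of Proposition 3.1 surjects onto $S$, and has the same rank as this target in every degree. So it injects into the target. Hence $w$ is injective on $S$. ∎

## 4. The complex bordism of $M\mathrm{String}$

Let $F\subset E_*$ be the subgroup of classes $S^n\to E$ that extend over $\Sigma^nH\mathbb F_2$. It is killed by 2.

**Theorem 4.1.** *$E_*=A+F$, and $F$ is the torsion subgroup of $E_*$.*

By Lemma 2.1 we may localize at 2. We may then replace $MU$ by $BP$, since $MU_{(2)}$ is a wedge of suspensions of $BP$. In this section homology has coefficients in $\mathbb F_2$, and the lower-case notation is independent of Sections 2 and 3.

We use **Margolis's theorem** [Mar]: if $X$ is bounded below and of finite type, then $[H\mathbb F_2,X]_*\to\operatorname{Hom}_{\mathcal A}(H^*X,\mathcal A)$ is an isomorphism. Here $\mathcal A$ is the Steenrod algebra.

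### 4.1. Homology

Write $H_*MO=\mathbb F_2[b_1,b_2,\dots]$ and $b(z)=z+b_1z^2+\cdots$. The Milnor primitives $Q_j$ act as commuting derivations of square zero, lowering degree by $r_j=2^{j+1}-1$. Their action on $H_*\mathbb{RP}^\infty$ gives, coefficientwise,
$$Q_jb(z)=z^{r_j+1}b'(z).$$

Let $\mathrm{AH}(t)=\exp\sum_k t^{2^k}/2^k$ be the Artin–Hasse series. Define the Witt generators $x_i$ of $H_*MO$ (cf. [Hus, Bak]) by
$$b(z)/z=\prod_{i\ge1}\mathrm{AH}(x_iz^i).$$
Then $zb'/b=\sum s_mz^m$, where $s_0=1$ and $s_{2^kn}=x_n^{2^k}$ for odd $n$. Put $s_m=0$ for $m<0$. Expanding $Q_jb/b$ gives
$$\sum_{2^ki=m}x_i^{2^k-1}Q_jx_i=s_{m-r_j}.\tag{4.1}$$
In particular $Q_jx_n=s_{n-r_j}$ for odd $n$.

Let $\alpha(i)$ denote the number of ones in the binary expansion of $i$.

**Lemma 4.2.** *The algebra $\mathcal H=H_*R$ embeds in $H_*MO$ as the polynomial algebra on*
$$x_i^{2^{4-\alpha(i)}}\quad(\alpha(i)\le3),\qquad x_i\quad(\alpha(i)\ge4).$$
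*The image $C$ of $H_*U$ is the polynomial algebra on the first family and the squares of the second.*

*Proof.* By Stong and Singer [Sto, Sin]:

- $H^*BO\to H^*B\mathrm{String}$ is onto, and its target is polynomial with one generator in each degree $m$ such that $\alpha(m-1)\ge3$.
- The image of $H^*BU\to H^*BU\langle6\rangle$ is polynomial with one generator in each even degree $m$ such that $\alpha(m-1)\ge3$.

Also $H_*BU\to H_*BO$ is injective. So, under the Thom isomorphism, $\mathcal H$ and $C$ are sub-Hopf algebras of $H_*BO$ with the same Poincaré series as the stated algebras.

The stated algebras are also sub-Hopf algebras. Indeed, they are tensor products of Frobenius images of the Witt Hopf algebras $\mathbb F_2[x_n,x_{2n},x_{4n},\dots]$ for odd $n$.

Finally, a graded sub-Hopf algebra of $H_*BO$ is determined by its Poincaré series. Under Schoeller's equivalence [Sch] it corresponds to a submodule $D$ of the Dieudonné module of $H_*BO$, which is the cyclic group $\mathbb Z/2^{k+1}$ in degree $2^kn$. Its Poincaré series is $\prod_m(1+q^m)^{\operatorname{length}D_m}$, and this determines each subgroup $D_m$. ∎

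### 4.2. The main calculation

Call an index *special* if it has the form $2^k-1$, and put $\xi_k=x_{2^k-1}$. By (4.1),
$$Q_j\xi_k=\xi_{k-j-1}^{2^{j+1}},$$
where $\xi_0=1$ and negative subscripts give zero. Let
$$\Xi=\mathbb F_2[\xi_1^8,\xi_2^4,\xi_3^2,\xi_4,\xi_5,\dots],\qquad L=\mathcal H/\Xi_{>0}\mathcal H .$$
Thus $L$ is polynomial on the generators with non-special index, and $Q_0,Q_1,Q_2$ act on it. Let $\bar C\subset L$ be the image of $C$.

Put $\mathbb V=\mathbb F_2[v_0,v_1,v_2]$ and $\mathfrak m=(v_0,v_1,v_2)$. For a module $N$ over the exterior algebra on $Q_0,Q_1,Q_2$, define the complex
$$K(N)=N\otimes\mathbb V,\qquad d=v_0Q_0+v_1Q_1+v_2Q_2 .$$
It is bigraded by *stem* and *filtration*. An element of $N$ has stem equal to its degree and filtration 0. The element $v_j$ has stem $r_j-1$ and filtration 1.

**Proposition 4.3.** *$H(K(L))=\mathbb V\bar C+Q_0Q_1Q_2L$, and its $v_0$-power torsion is $Q_0Q_1Q_2L$.*

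Write $K=K(L)$ and $y_k=s_{2k}$, so that $y_{2k}=y_k^2$. For $\alpha(k)\ge3$ we have
$$dx_{2k+1}=v_0y_k+v_1y_{k-1}+v_2y_{k-3}.$$
Let $G$ be the quotient of $\bar C\otimes\mathbb V$ by these elements. It maps to $H(K)$. We shall identify $H(K)/Q_0Q_1Q_2L$ with an explicit quotient of $G$.

**Step 1: homology with respect to one $Q_j$.** We claim that, for $j\le2$,
$$H(L;Q_j)=\bar C/(Q_jx_n:\ n\text{ odd},\ \alpha(n)\ge4).\tag{4.2}$$

Write $Q=Q_j$ and $r=r_j$. For odd $n$ we have $n+r=(n-1)+2^{j+1}$, so
$$\alpha(n+r)\le\alpha(n).\tag{4.3}$$
Moreover $\alpha(n+r)\le3$ when $n$ is special.

Let $m$ be even with $\alpha(m)\ge4$. Then $m-r$ is non-special and $\alpha(m-r)\ge4$. By (4.1), $Qx_m\equiv x_{m-r}$ modulo decomposables. Replace each such generator $x_{m-r}$ by $Qx_m$. The remaining generators of odd degree are the non-special $x_n$ with $n$ in
$$\mathcal N=\{n\text{ odd}:\ \alpha(n)\ge4>\alpha(n+r)\}.$$

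For $n\in\mathcal N$, write $n=2^kn'+r$ with $n'$ odd and $k\ge1$. Then $Qx_n=x_{n'}^{2^k}$.

For fixed $n'$, put $f(k)=\alpha(2^kn'+r)$. Since $f(k-1)=\alpha(2^kn'+2r)$, inequality (4.3) shows that $f$ is nondecreasing. Also $2^kn'+r\in\mathcal N$ exactly when $f(k-1)<4\le f(k)$. This has three consequences.

- The map $n\mapsto n'$ is injective on $\mathcal N$.
- Since $f(0)<4$, either $n'\in\mathcal N$ or $\alpha(n')\le3$.
- If $n'=2^l-1$ is special, so is $n$. Indeed $l+j+1\ge\alpha(n)\ge4$, so $2^{j+1}n'+r=2^{l+j+1}-1$ lies in $\mathcal N$ and must equal $n$.

So $(L,Q)$ is a tensor product of two differential algebras. The first is polynomial on the $x_m$ and $Qx_m$, and its homology is polynomial on the $x_m^2$.

For the second, take the polynomial ring on the generators of $L$ with $\alpha(i)\le3$ and on the $x_n^2$, for non-special $n\in\mathcal N$. The second factor is the Koszul complex of the elements $Qx_n$ over this ring. These elements are powers of distinct variables, so its homology is the quotient by them.

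This gives a presentation of $H(L;Q)$ by generators in $\bar C$. The other generators of $\bar C$ are the $x_{m-r}^2=Qx_{2m-r}$, which vanish on the right of (4.2). This proves (4.2).

We now record the Poincaré series. Write $\bar C=C^{\rm ev}\otimes C^{\rm odd}$ according to the parity of the index $i$ of the generators. Then $C^{\rm odd}$ is polynomial on the $y_{2^i+1}^2$ with $i\ge2$, and on the $y_n$ with $n$ odd, non-special and $\alpha(n)\ge3$.

The relations in (4.2) say that $y_l=0$ whenever $\alpha(l+2^j-1)\ge3$. For $j=0$, the quotient of $C^{\rm odd}$ is polynomial on the $y_{2^i+1}^2$.

For $j=1,2$, the relations kill $y_n^2$ for every odd non-special $n$. The quotient is then exterior on those generators $y_n$ with $\alpha(n+2^j-1)\le2$. These indices are
$$n=2^{e+i}+2^{e+j}-2^j+1\qquad(i\ge2,\ e\ge1).$$
In all three cases the quotient of $C^{\rm odd}$ has Poincaré series
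$$\prod_{i\ge2,\ e\ge1}\Big(1+q^{2(2^{e+i}+2^{e+j}-2^j+1)}\Big).\tag{4.4}$$

**Step 2: an explicit quotient of $G$.** For $i\ge2$, take variables $\gamma_i$ of stem $2^{i+1}+2$ and filtration 0. Let $\Gamma$ be the subalgebra of $C^{\rm ev}\otimes\mathbb V[v_0^{-1},\gamma_2,\gamma_3,\dots]$ generated over $C^{\rm ev}\otimes\mathbb V$ by the elements
$$g(i,e,\mu)=\gamma_i^{2^e}\mu/v_0^{2^e-1},$$
where $e\ge1$ and $\mu$ is a monomial of degree $2^e-1$ in $v_0,v_1,v_2$. Then
$$\Gamma=C^{\rm ev}\otimes\bigoplus_{\mathbf n}\Big(\prod_i\gamma_i^{2n_i}\Big)\,v_0^{-k(\mathbf n)}\mathfrak m^{k(\mathbf n)},\qquad k(\mathbf n)=\sum_i\big(2n_i-\alpha(n_i)\big).\tag{4.5}$$
Thus $\Gamma[v_j^{-1}]$ is free over $C^{\rm ev}\otimes\mathbb V[v_j^{-1}]$ on the squarefree monomials in the elements $\gamma_i^{2^e}(v_j/v_0)^{2^e-1}$. This basis has Poincaré series (4.4).

Put $u=1+(v_1/v_0)t+(v_2/v_0)t^3$, and define
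$$Y=\sum_k\bar y_kt^k=\sum_{i\ge2,\ e\ge0}\big(\gamma_it^{2^i+1}\big)^{2^e}u^{2^e-1}.$$
This series has three properties.

- Its even part is $Y^2$, because the even part of $u$ is 1. So $\bar y_{2k}=\bar y_k^2$.
- The exponents in its $(i,e)$ term lie between $2^{i+e}+2^e$ and $2^{i+e+1}-3$. So $\bar y_n=0$ for special $n$, and $\bar y_{2^i+1}=\gamma_i$.
- The series $uY=\sum(\gamma_it^{2^i+1}u)^{2^e}$ involves only exponents $k$ with $\alpha(k)\le2$. So $v_0\bar y_k+v_1\bar y_{k-1}+v_2\bar y_{k-3}=0$ when $\alpha(k)\ge3$.

For odd $n$ with $\alpha(n)\ge3$, the coefficient $\bar y_n$ is a sum of generators $g(i,e,\mu)$. Hence $y_k\mapsto\bar y_k$ defines a map of $C^{\rm ev}\otimes\mathbb V$-algebras $G\to\Gamma$.

We show by induction on the stem that this map is onto. First, $g(i,1,v_0)=\bar y_{2^i+1}^2$. If $v_0\mid\mu$ and $e\ge2$, then $g(i,e,\mu)$ is a product of two generators $g(i,e-1,\cdot)$.

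Otherwise $\mu=v_1^{2^e-1-l}v_2^l$ with $0\le l<2^e$. This generator occurs, with the odd coefficient $\binom{2^e-1}{l}$, in $\bar y_n$ for
$$n+1=2^{i+e}+2^{e+1}+2l .$$
Here $n$ is odd, $\alpha(n)\ge3$, and $n$ determines $(i,e,l)$. So every other term of $\bar y_n$ has $v_0\mid\mu$ and is already in the image. This proves surjectivity.

**Step 3: comparison after inverting any $v_j$.** Call a $\mathbb V$-algebra $\mathbb V'$ *good* if
$$G\otimes_{\mathbb V}\mathbb V'\longrightarrow H(K\otimes_{\mathbb V}\mathbb V')$$
is onto and has the same kernel as $G\otimes_{\mathbb V}\mathbb V'\to\Gamma\otimes_{\mathbb V}\mathbb V'$. Localizations of good algebras are good.

First we show that $\mathbb V_j=\mathbb V[v_j^{-1}]/(v_0,\dots,v_{j-1})$ is good. The ratios $v_l/v_j$ with $l>j$ have positive stem. So all the modules involved are finite-dimensional in each bidegree.

Filter $K\otimes_{\mathbb V}\mathbb V_j$ by powers of the ideal $(v_l:l>j)$. The resulting spectral sequence starts with $H(L;Q_j)\otimes\mathbb V_j$. By (4.2), all its classes are represented by cycles in $\bar C\otimes\mathbb V_j$. So it collapses, and $G\otimes_{\mathbb V}\mathbb V_j$ surjects onto the cohomology.

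By (4.2) and Nakayama's lemma, $G\otimes_{\mathbb V}\mathbb V_j$ is no larger than $H(L;Q_j)\otimes\mathbb V_j$ in any bidegree. So this surjection is an isomorphism. By (4.4), the surjection onto $\Gamma\otimes_{\mathbb V}\mathbb V_j$ is an isomorphism too.

Next we prove a gluing statement. Suppose that some $v_j$ is invertible in $\mathbb V'$, that $v\in\mathbb V'$ is a non-zero-divisor, and that $\mathbb V'/v$ and $\mathbb V'[v^{-1}]$ are good. We claim that $\mathbb V'$ is good.

Put $M=H(K\otimes_{\mathbb V}\mathbb V')$ and $\Gamma'=\Gamma\otimes_{\mathbb V}\mathbb V'$; the latter is free over $\mathbb V'$. Since $\mathbb V'/v$ is good, $M\to H(K\otimes_{\mathbb V}\mathbb V'/v)$ is onto. The long exact sequence shows that $v$ is injective on $M$ and that $M/v=\Gamma'/v$. Since $\mathbb V'[v^{-1}]$ is good, we get
$$\Gamma'\subset M\subset\Gamma'[v^{-1}].$$
The first inclusion is an isomorphism modulo $v$, so $\Gamma'\cap vM=v\Gamma'$. It follows that $M=\Gamma'$, as claimed.

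Apply this first to $\mathbb F_2[v_1,v_2^{\pm1}]$ with $v=v_1$. Then apply it to $\mathbb V[v_1^{-1}]$ and $\mathbb V[v_2^{-1}]$ with $v=v_0$. Together with $\mathbb V_0$, this gives compatible isomorphisms
$$H(K)[v_j^{-1}]\cong\Gamma[v_j^{-1}]\qquad(j=0,1,2).\tag{4.6}$$

**Step 4: removing the localization.** The following argument is a form of the Bernstein–Gelfand–Gelfand correspondence. Let $\check C$ be the Čech complex, in degrees $0,1,2$,
$$\bigoplus_j\mathbb V[v_j^{-1}]\to\bigoplus_{i<j}\mathbb V[(v_iv_j)^{-1}]\to\mathbb V[(v_0v_1v_2)^{-1}].$$
Its cohomology groups are $\mathbb V$, $0$ and $\mathbb V^-$. Here $\mathbb V^-$ is spanned by the monomials with all three exponents negative, so it lies in filtrations at most $-3$. Grade $K\otimes_{\mathbb V}\check C$ by filtration plus Čech degree.

By (4.6), a spectral sequence computes $H(K\otimes_{\mathbb V}\check C)$ from the Čech cohomology of $\Gamma$. By (4.5), this Čech cohomology is as follows:

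- In degree 0, it agrees with $\Gamma$ in filtrations $s\ge0$.
- In degree 1, it vanishes.
- In degree 2, it lies in filtrations at most $-3$.

So $H^s(K\otimes_{\mathbb V}\check C)$ embeds in $\Gamma$ for $s\ge0$. We obtain a $\mathbb V$-linear map $H(K)\to\Gamma$. Its composite with $G\to H(K)$ is the surjection of Step 2.

To find its kernel, use the exact sequence
$$H^{s-3}(K\otimes_{\mathbb V}\mathbb V^-)\to H^s(K)\to H^s(K\otimes_{\mathbb V}\check C).$$
The first group vanishes for $s>0$. For $s=0$ it is spanned by the classes $h/(v_0v_1v_2)$ with $h\in L$. Following such a class through the three terms of $\check C$ gives $Q_0Q_1Q_2h$. Hence
$$H(K)/Q_0Q_1Q_2L\cong\Gamma .$$
The ring $\Gamma$ has no $v_0$-torsion, and $v_0Q_0Q_1Q_2h=d(Q_1Q_2h)$. This proves Proposition 4.3. ∎

### 4.3. Proof of Theorem 4.1

The $E_2$-term of the Adams spectral sequence for $BP\wedge R$ is the cohomology of $\mathcal H[v_0,v_1,\dots]$ with differential $\sum v_jQ_j$.

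For $n\ge2$ put $\mathcal H^{(n)}=\bigcap_{j>n}\ker Q_j$, and write $\mathcal H'=\mathcal H^{(2)}$. These subalgebras contain $C$ and exhaust $\mathcal H$. For $n\ge3$ we have $\xi_{n+1}\in\mathcal H^{(n)}$ and $Q_n\xi_{n+1}=1$. So
$$\mathcal H^{(n)}=\mathcal H^{(n-1)}\oplus\xi_{n+1}\mathcal H^{(n-1)}.\tag{4.7}$$
Hence each inclusion $\mathcal H^{(n-1)}[v_0,\dots,v_{n-1}]\subset\mathcal H^{(n)}[v_0,\dots,v_n]$ is a quasi-isomorphism. The $E_2$-term is therefore $H(K(\mathcal H'))$.

Let $\Xi'=\Xi\cap C$. By (4.7), $\mathcal H=\Xi\otimes_{\Xi'}\mathcal H'$. So $\mathcal H'$ is free over $\Xi'$, and $\mathcal H'/\Xi'_{>0}\mathcal H'=L$. Filter the pair $(\mathcal H',C)$ by the ideals generated by $\Xi'_{\ge k}$. The successive quotients are sums of shifts of $(L,\bar C)$.

The conclusion of Proposition 4.3 passes to extensions of such pairs. Indeed, both kinds of generating cycles lift to cycles, so the long exact cohomology sequences break into short exact ones. Only finitely many stages matter in each stem. Therefore
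$$H(K(\mathcal H'))=\mathbb VC+Q_0Q_1Q_2\mathcal H',\tag{4.8}$$
and the $v_0$-power torsion is $Q_0Q_1Q_2\mathcal H'$.

The classes in $\mathbb VC$ come from the Adams spectral sequence of $BP\wedge U$. That sequence is concentrated in even stems and collapses. So these classes are permanent cycles, represented by elements of $A$.

Now let $h\in\mathcal H'$ and put $h_n=h\xi_4\cdots\xi_{n+1}$, so that $Q_nh_n=h_{n-1}$ for $n\ge3$. Let $\mathcal E$ be the exterior algebra on all the $Q_j$, and write $Q_I=\prod_{j\in I}Q_j$. The formula
$$\omega\longmapsto\sum_I\big\langle\omega,\ Q_{\{0,\dots,n\}\setminus I}\,h_n\big\rangle\,Q_I\qquad(n\gg0)$$
defines an $\mathcal E$-linear map $H^*R\to\mathcal E$. Its constant term is evaluation on $Q_0Q_1Q_2h$.

It extends to an $\mathcal A$-linear map $H^*(BP\wedge R)=\mathcal A\otimes_{\mathcal E}H^*R\to\mathcal A$. By Margolis's theorem, $Q_0Q_1Q_2h$ is represented by an element of $F$.

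By (4.8), the spectral sequence collapses, and $A+F$ surjects onto every filtration quotient. Each homotopy group is finitely generated over $\mathbb Z_{(2)}$, and elements of sufficiently high Adams filtration are divisible by 2. Nakayama's lemma gives $BP_*R=A+F$.

Finally, a nonzero torsion element is detected by a $v_0$-power torsion class. So it has filtration 0 and agrees with an element of $F$ modulo higher filtration. The difference is torsion of positive filtration, hence zero. ∎

## 5. Proof of Theorems A and B

Localize at a prime $p$. Put $d=8$ if $p=2$, $d=3$ if $p=3$, and $d=1$ otherwise.

**Proposition 5.1.** *There is a map $\tau:MU\to R$ of degree $d$ on $\pi_0$. For $p=2$ it can be chosen to induce zero on mod 2 homology.*

*Proof.* Write $H_*(BP;\mathbb F_p)=\mathbb F_p[m_1,m_2,\dots]$, where $\ell(z)=z+\sum m_iz^{p^i}$ is the logarithm. Put
$$I=(m_1^4,m_2^2,m_3,\dots),\qquad I=(m_1^3,m_2,\dots),\qquad I=(m_1,m_2,\dots)$$
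for $p=2$, $p=3$ and $p>3$ respectively. The quotient by $I$ is dual to a sub-Hopf algebra of $H^*BP$ of dimension $d$.

There is a finite spectrum $Y$ with $d$ cells, all even-dimensional, whose cohomology is free over this sub-Hopf algebra on a class of degree 0. For $p=2$ take the Hopkins–Mahowald complex $DA(1)$ [Mat]. For $p=3$ take $\Sigma^{-4}\mathbb{HP}^3$, and otherwise take the sphere. The unit extends to a map $Y\to BP$, and $H_*Y\to H_*BP/I$ is an isomorphism.

Consider the image of $\pi_*(U\wedge BP)\to H_*(BP;\mathbb F_p)$. Over the target, the group law and $\ell$ are additive, and $\sigma(\chi)$ becomes $\ell(z_\chi)$. Write $1/\ell(z)=\sum c_nz^{n-1}$. Applying the rational identity (2.2) to $\ell(z_a),\ell(z_b),\ell(z_t)$, we see that $P_t(a,b)$ becomes
$$\sum_nc_n\Big(z_b^{n-1}-(z_b+z_t)^{n-1}-z_a^{n-1}+(z_a+z_t)^{n-1}\Big).$$
So the image contains $c_n$ whenever $n-1$ is positive and not a power of $p$. In particular it contains the following elements:

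- for $p=2$: $c_4=m_1^4$, $c_6=m_2^2+m_1^6$, and $c_{2^k-1}$ for $k\ge3$;
- for $p=3$: $c_6=-m_1^3$, and $c_{3^k-1}$ for $k\ge2$;
- for $p>3$: $c_{p^k-1}$ for $k\ge1$.

Since $c_{p^k-1}\equiv-m_k$ modulo decomposables, these elements form a regular sequence generating $I$. So multiplication identifies $H_*BP$ with the tensor product of $H_*Y$ and the polynomial algebra on them.

Lift the monomials of this algebra to classes $g_i\in\pi_*(U\wedge BP)$, with $g_0=1$. Multiplication by the $g_i$ defines a map of $U$-modules
$$\bigvee_i\Sigma^{|g_i|}U\wedge Y\longrightarrow U\wedge BP .$$
It is an equivalence after applying $H\mathbb F_p\wedge_U-$. Both sides are connective and of finite type, so it is an equivalence. Thus $U\wedge Y$ has even homotopy, and there is a unit-preserving retraction $\rho:U\wedge BP\to U\wedge Y$.

Let $DY$ be the Spanier–Whitehead dual. Then $U\wedge Y\wedge DY$ also has even homotopy. So the coevaluation $S^0\to U\wedge Y\wedge DY$ extends over $Y$. Composing with evaluation and with $U\to R$ gives $\tau_0:Y\to R$, of degree $\chi(Y)=d$ on the bottom cell. Define $\tau$ as the composite
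$$MU\to BP\to U\wedge BP\xrightarrow{\ \rho\ }U\wedge Y\xrightarrow{1\wedge\tau_0}U\wedge R\to R .$$

Let $p=2$. Through degree $12=\dim Y$, the cohomology $H^*(R;\mathbb F_2)$ is spanned by the Thom class and its images under $\mathrm{Sq}^8$ and $\mathrm{Sq}^{12}$. Since $d$ is even, $\tau_0^*$ kills the Thom class. So $\tau_0$, and hence $\tau$, is zero on homology. ∎

**Proof of Theorems A and B.** It suffices to prove the upper bounds one prime at a time. Let $\bar\tau:MU\wedge R\to R$ be $\tau\wedge1$ followed by multiplication. Let $h:\Omega_*\to E_*$ be the Hurewicz map. Then:

1. $\bar\tau h(x)=dx$.
2. $\bar\tau(J)\subset\mathrm{Cay}_T$. This follows from $\bar\tau\circ(1\wedge\Psi)=\Psi\circ(\bar\tau\wedge1)$ and (2.3).
3. $\bar\tau(F)=0$. At odd primes $F=0$. At 2, any composite $\Sigma^nH\mathbb F_2\to E\xrightarrow{\bar\tau}R$ is zero on homology, hence null by Margolis's theorem.

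Let $x\in\ker\phi$. By Theorem 4.1, write $h(x)=a+f$ with $a\in A$ and $f\in F$. Since $f$ is torsion, $w(a)=w(h(x))=0$. By Corollary 3.2, $a\in J$. Therefore
$$dx=\bar\tau(a)\in\mathrm{Cay}_T .$$

If $x$ is torsion, then $h(x)\in F$ by Theorem 4.1, so $dx=0$.

Both bounds are attained, because $\Omega_3=\mathbb Z/24$ lies in $\ker\phi$ and $\mathrm{Cay}$ vanishes in that dimension. ∎

## 6. Proof of Theorem C

In this section homology and cohomology have coefficients in $\mathbb F_3$. Cubing is linear and multiplicative. So we may define a ring homomorphism $\kappa:\Omega_*\to H_*BSO$, which divides degrees by 3, by
$$\langle y,\kappa[M]\rangle=\langle y(TM)^3,[M]\rangle\qquad(y\in H^*BSO).$$

We use two standard facts. The Steenrod operation $\mathcal P^1$ is a derivation, so it kills cubes. On a closed oriented manifold, $\mathcal P^1$ into the top degree is multiplication by $p_1$ (Wu's formula).

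**Proposition 6.1.** *$\kappa(\mathrm{Cay})=0$.*

*Proof.* Let $q_1,\dots,q_4$ be the elementary symmetric functions of the $e_i^2\in H^4BT$. Put
$$a=q_1,\qquad b=q_2-q_1^2,\qquad g_5=aq_4+bq_3,$$
$$g_9=q_3^3-a^2q_3q_4+abq_3^2-a^3bq_4,\qquad g_{12}=q_4^3+b^2q_4^2+b^4q_4 .$$
By Toda [Tod], the image of $H^*BF_4\to H^*BT$ is
$$\mathcal I=\mathbb F_3[a,b,g_5,g_9,g_{12}]/(g_5^3+ab^2g_5^2-a^3g_{12}-b^3g_9).$$
The kernel is generated by four classes, of degrees $9,21,25,26$, obtained from the degree 4 generator by Steenrod operations.

Direct calculation from $\mathcal P^1e_i=e_i^3$ gives
$$\mathcal P^1a=a^2-b,\quad \mathcal P^1b=ab,\quad \mathcal P^1g_5=\mathcal P^1g_{12}=0,\quad \mathcal P^1g_9=-g_5^2 .$$

The vertical tangent bundle has $p_1(\eta)=2a$. Put $D=\mathcal P^1+2a$. This is the action of $\mathcal P^1$ on a Thom module over $BT$, so $D^3=0$. We claim that $\mathcal I$ is free over $\mathbb F_3[D]/(D^3)$.

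Setting $e_3=e_4=0$ identifies $\mathbb F_3[a,b]$ with the symmetric summand of $\mathbb F_3[u]\otimes\mathbb F_3[u]$. Here $D$ acts on each factor by $Du^k=2(k+1)u^{k+1}$. Each factor is free, so $\mathbb F_3[a,b]$ is free.

Over $\mathbb F_3[a,b]$, the ring $\mathcal I$ has basis $g_5^ig_9^jg_{12}^k$ with $i\le2$. Give such a monomial weight $5i+11j+12k$. Both $\mathcal P^1$ and the relation for $g_5^3$ lower this weight. So $\mathcal I$ has a $D$-stable filtration whose quotients are sums of copies of $\mathbb F_3[a,b]$. This proves the claim. In particular $\ker D\subset\operatorname{im}D$.

Let $\pi_!$ be integration along the fibre of the universal Cayley bundle. It satisfies $D\pi_!=\pi_!\mathcal P^1$. So for every Pontryagin polynomial $y$, there is $g\in\mathcal I$ with
$$\pi_!\big(y(\eta)^3\big)=Dg\quad\text{in }\mathcal I.$$

Now let $M\to B$ be a Cayley bundle with $M$ string. Then $B$ is oriented and $p_1(B)=-2a$. Toda's four classes therefore pull back into the Pontryagin ring of $B$. They vanish there because their degrees are not divisible by 4. So $H^*BF_4\to H^*B$ factors through $\mathcal I$.

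By the Whitney formula, each number defining $\kappa[M]$ is a sum of terms
$$\big\langle\pi_!(y(\eta)^3)\,y'(TB)^3,[B]\big\rangle=\big\langle D\big(g\,y'(TB)^3\big),[B]\big\rangle .$$
On $B$ we have $D=\mathcal P^1-p_1(B)$. So each term vanishes by Wu's formula. ∎

Write $H_*BSO=\mathbb F_3[\beta_1,\beta_2,\dots]$, where $\beta_i$ is the image of the generator of $H_{4i}\mathbb{CP}^\infty$.

**Proposition 6.2.** *For each $j\ge1$ there is a string manifold $M_j$ of dimension $108j$ with $\kappa[M_j]=\pm(\beta_j+\text{decomposables})^9$.*

*Proof.* Put $n=18j+5$. Let $W$ be the dual tautological bundle on the complex Grassmannian $\mathrm{Gr}(3,n)$. Write $x_1,x_2,x_3$ for its Chern roots, $c_i$ for its Chern classes, and $s=\sum x_i^2$.

Let $Z$ be the zero locus of a transverse section of $\Lambda^2W\oplus\Lambda^2W$. It has real dimension $108j$, and
$$TZ=nW-W\otimes W^*-2\Lambda^2W .$$
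Integrally,
$$p_1(Z)=ns-(6s-2c_1^2)-2(s+c_1^2)=3(6j-1)s.$$
The class $c_3(\Lambda^2W)$ is the Schubert class of the partition $(2,1)$, which is self-dual on $\mathrm{Gr}(3,5)$. Hence
$$\langle c_3^{18j},[Z]\rangle=\langle c_3(\Lambda^2W)^2,[\mathrm{Gr}(3,5)]\rangle=1.$$

Let $y\in H^{36j}BSO$. Since $(c_1,c_2)=(c_1,s)$, we can write
$$y(TZ)=\lambda c_3^{6j}+c_1f+sf',\qquad\lambda\in\mathbb F_3.$$
We have $c_1^3=\mathcal P^1c_1$ and $s^3=\mathcal P^1\sum x_i^4$. Also $p_1(Z)\equiv0\pmod 3$. Wu's formula therefore gives $\langle y(TZ)^3,[Z]\rangle=\lambda$.

To find $\lambda$, set $x_1=x_2=x_3=x$ in the universal expression for $y(TZ)$. This kills $c_1$ and $s$. The total Pontryagin class becomes
$$(1+x^2)^{3n-6}=(1+x^2)^{9(6j+1)}.$$
So the functional $y\mapsto\lambda$ is the degree $36j$ part of $(1+\beta_1+\beta_2+\cdots)^{9(6j+1)}$. This part is $(\beta_j+\text{decomposables})^9$.

It remains to replace $Z$ by a string manifold. Put $\zeta=(6j-1)(\psi^2W-W)$, where $\psi^2$ is the Adams operation. The bundle $TZ-\zeta$ is pulled back from $BU(3)$, where its $p_1$ vanishes. So it is string. Also $p(\zeta)\equiv1\pmod3$.

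By the Adams conjecture [Qui], the stable spherical fibration of $\zeta$ has order a power of 2. So the Thom spectra $Z^{\zeta-TZ}$ and $Z^{-TZ}$ are equivalent at 3. The top homology class of the latter is spherical.

The Pontryagin–Thom construction now gives a map $M_j\to Z$ of degree prime to 3, with $TM_j$ stably the pullback of $TZ-\zeta$. This manifold is string, and its mod 3 Pontryagin numbers are those of $\pm Z$. ∎

**Proof of Theorem C.** By Proposition 6.1, $\kappa$ vanishes on $\mathrm{Cay}$. The classes $\kappa[M_j]$ are algebraically independent, so $\dim\kappa(\Omega_{108j})\ge\mathrm{part}(j)$.

The 3-torsion of $\pi_*\mathrm{tmf}$ lies in degrees $3,10,13,20,27,30,37,40$ modulo 72 [Bau]. So $\pi_{108j}\mathrm{tmf}$ has none. Its rank is the dimension of the space of modular forms of weight $54j$, which is at most $\frac92j+1$.

Hence $(\Omega_{108j}/\ker\hat\phi)\otimes\mathbb F_3$ has dimension at most $\frac92j+1$. This bounds the codimension of $\kappa(\ker\hat\phi\cap\Omega_{108j})$ in $\kappa(\Omega_{108j})$, and the theorem follows. ∎
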